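# Exact Clustering Costs in Excluded-minor Graphs in Sublinear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

A coreset lets one estimate the $k$-Median cost of a set of centers without scanning the input. We show that in excluded-minor graphs even the *exact* cost can be computed without scanning the input. After $O(n^{3/2})$ preprocessing of an $n$-vertex graph with real edge lengths, our deterministic data structure returns the cost of any $k$ centers in time $O(kn^{\alpha}+n^{1-c})$. Edge lengths can be changed in time $O(n^\alpha)$. Here $\alpha>0$ is an arbitrarily small constant, and $c>0$ depends only on $\alpha$ and the excluded minor.

To our knowledge, this gives the first truly subquadratic algorithm for the exact median and the sum of all distances in edge-weighted excluded-minor graphs. It also gives the first exact distance oracle for these graphs with sublinear update and query time, and it lets us construct coresets in sublinear time while the metric changes.

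The corresponding results for planar graphs rely on a planar embedding. We replace the embedding by an iterative reduction of the sites of a Voronoi diagram, which needs only that minors of the graph are sparse and that the graph has small separators.

## 1 Introduction

Let $G=(V,E)$ be a connected graph on $n$ vertices with nonnegative real edge lengths and shortest-path metric $d$. The data set is given by weights $w:V\to\mathbb R_{\ge0}$ with support $X$. For an integer $z\ge1$, the cost of a center set $C\subseteq V$ is
$$\mathrm{cost}_z(X,C):=\sum_{x\in X}w(x)\cdot d(C,x)^z .$$
The cases $z=1$ and $z=2$ are the $k$-Median and $k$-Means objectives. The $k$-Center objective is $\max_{x\in X}d(C,x)$.

Evaluating the cost of a single center set takes a shortest-path computation on the whole graph, and clustering algorithms evaluate many. Braverman, Jiang, Krauthgamer and Wu [BJKW21] showed how to avoid this when $G$ excludes a fixed minor. They construct an *$\epsilon$-coreset*, which is a reweighted subset of $X$ that preserves the $k$-Median cost of every $k$ centers within a factor $1\pm\epsilon$, and its size is $\mathrm{poly}(k/\epsilon)$.

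Coresets have two inherent limitations. First, they cannot be exact. On a path with unit edges, the second difference of $v\mapsto\mathrm{cost}_1(X,\{v\})$ at an inner vertex $x$ equals $2w(x)$, so an exact coreset must keep every inner point. Second, a coreset is tied to one metric, and changing a single edge length may invalidate it. This raises the following question.

**Question 1.1.** Can an edge-weighted excluded-minor graph be preprocessed in truly subquadratic time, so that the exact cost of a center set can be computed in time $n^{1-\Omega(1)}$? Can this be done while edge lengths change?

Already for $k=1$, a positive answer means that the exact median can be found polynomially faster than by $n$ shortest-path computations. For planar graphs, subquadratic time was first achieved by Cabello [Cab19]. For excluded-minor graphs it was achieved when all edges have unit length [LW24, KZ25]. We know of no such result for general lengths.

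### 1.1 Our Results

We answer both parts of Question 1.1 positively.

**Theorem 1.2 (Exact Cost Oracle).** Fix integers $h\ge5$ and $z\ge1$, and $\alpha\in(0,1/2]$. There are $c=\Omega\big(\alpha/(h^2\sqrt{\log h})\big)$ and a deterministic data structure for $K_h$-minor-free graphs with the following worst-case bounds.

1. It is built in time $O(n^{3/2})$.
2. An edge length or a vertex weight can be changed in time $O(n^\alpha)$.
3. Given a set $C$ of $k\ge1$ centers, it returns $\mathrm{cost}_z(X,C)$ and $\max_{x\in X}d(C,x)$ in time $O(kn^\alpha+n^{1-c})$. Afterwards, it returns $d(C,x)$ for any given $x$ in time $O(n^\alpha)$.

The theorem also holds when the two directions of an edge have different lengths (Remark 4.6). Table 1 compares its consequences with earlier results.

**Table 1.** Exact algorithms. The last column bounds both update time and query time.

| Graph family | Sum of all distances | Distances under length updates |
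|---|---|---|
| Bounded treewidth | $\tilde O(n)$ [CK09] | $\tilde O(1)$ [CZ00] |
| Planar | $\tilde O(n^{5/3})$ [GKMSW21] | $\tilde O(n^{2/3})$ [FR06, Kle05] |
| $K_h$-minor-free, unit lengths | $n^{2-\Omega(1/h)}$ [LW24, KZ25] | not applicable |
| $K_h$-minor-free, real lengths (Dijkstra) | $\tilde O(n^2)$ | $\tilde O(n)$ |
| $K_h$-minor-free, real lengths (**this paper**) | $n^{2-\Omega(1/(h\sqrt{\log h}))}$ | $n^{1-\Omega(1/(h^2\sqrt{\log h}))}$ |

**Exact Medians.** We compute the cost of every single center, and hence the exact median and the sum of all distances, in truly subquadratic time (Corollary 5.1). The saving in the exponent is within a factor $O(\sqrt{\log h})$ of the one known for unit lengths. Some structural assumption is needed, because in general sparse graphs such an algorithm would refute the Strong Exponential Time Hypothesis (see [RV13, Cab19]).

**Dynamic Distances.** Taking $k=1$ gives an exact distance oracle with sublinear update and query time (Corollary 5.2). Its core is a version of Dijkstra's algorithm that runs in sublinear time after preprocessing, as the algorithm of Fakcharoenphol and Rao [FR06] does in planar graphs.

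**Coresets in a Changing Metric.** After any sequence of updates, we can produce a coreset of the size given in [BJKW21] in time $\mathrm{poly}(k/\epsilon)\cdot\tilde O(n^{1-c})$ (Corollary 5.3).

**Limitations.** Our savings in the exponent are small and depend on $h$, so we do not improve the planar bounds. We do not know whether they can be made independent of $h$, a question raised for the unit-length diameter in [KPPS25]. We also do not improve the size of coresets.

### 1.2 Technical Contributions

We start from the standard division of $G$ into pieces with at most $r$ vertices and $b=O(\sqrt r)$ boundary vertices. If a piece $P$ contains no center in its interior, then for every $x\in P$,
$$d(C,x)=\min_{p}\ \{d(C,p)+d_P(p,x)\},$$
where $p$ ranges over the boundary of $P$. This is a min-linear representation in the sense of [BJKW21], or equivalently an additively weighted Voronoi diagram with $b$ sites. We may spend $\mathrm{poly}(r)$ time on each piece in advance, but at query time we must process it in time $r^{1-\Omega(1)}$.

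**Iterative Site Reduction.** Diagrams with $O(1)$ sites can be handled by orthogonal range searching, as in [CK09]. To reach this case, observe that contracting the Voronoi cells gives a minor, so most cells have $O(1)$ neighbors. Removing such a site changes the diagram by a term that involves only the site and its neighbors. We remove a constant fraction of the sites and repeat, as in Kirkpatrick's point-location hierarchy [Kir83]. This writes the cost of the piece *exactly* as a signed sum of $O(b)$ terms, each with $O(1)$ sites.

**Finding Neighbors without an Embedding.** The difficulty is to find the terms. Testing all pairs of sites takes time $b^2\approx r$, which is no better than scanning the piece. We therefore subdivide the piece into much smaller parts, and compute the diagram only on the vertices that separate these parts. Two cells can be neighbors only if they enter a common part. We prove that just $b\cdot r^{1/5}$ pairs do so, up to a constant factor. Listing these pairs part by part would again be too slow, because the same pairs recur in many parts. We avoid the repetition by merging parts that share a site.

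**Dijkstra's Algorithm without the Monge Property.** It remains to compute $d(C,p)$ for all boundary vertices $p$. In Dijkstra's algorithm the sites of a piece appear one at a time. We collect them in a small buffer, and relax all edges of a full buffer at once using site reduction. Sites that are still in the buffer are served by a structure based on the VC-dimension of balls.

### 1.3 Related Work

The size of $k$-Median coresets for excluded-minor graphs was reduced to $k\epsilon^{-2}\,\mathrm{polylog}(k/\epsilon)$ in [CDRSS25]. Approximation schemes for these graphs appear in [CKM19], and faster ones for planar graphs in [CPP19]. The analysis in [CKM19] also contracts Voronoi cells to obtain a sparse minor.

Using Voronoi diagrams inside the pieces of a division is due to Cabello [Cab19], and was developed further in [GKMSW21]. Charalampopoulos and Karczmarz [CK22] combined such diagrams with [FR06] to maintain single-source distances in dynamic planar graphs. Theorem 1.2 can be seen as carrying this line of work over to all excluded minors.

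A second line of work exploits the bounded VC-dimension of balls in excluded-minor graphs [CEV07, BT15]. It yields subquadratic algorithms for unit lengths [DHV20, LW24, KZ25], and a static subquadratic-space distance oracle for real lengths [KZ25]. Ball computations suit maximum-type objectives, and we recall that a recent preprint of Zheng obtains real-weighted eccentricities in subquadratic time. We therefore claim no priority for the static radius and diameter, which our method gives as by-products.

## 2 Preliminaries

**Notations.** We work on a real RAM, and treat $h$, $z$ and $\alpha$ as constants except in exponents of $n$ and $r$. The notation $\tilde O$ hides a factor $(\log n)^{O_h(1)}$. For a graph $P$, we write $|P|$ for its number of vertices and $d_P$ for its shortest-path metric. We use three standard facts.

**Fact 2.1 (Sparsity [Kos84, Tho84]).** There is $\kappa=O(h\sqrt{\log h})$, with $\kappa\ge1$, such that every simple $K_h$-minor-free graph on $m$ vertices has at most $\kappa m$ edges.

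Throughout, $K:=\lceil8\kappa\rceil$.

**Fact 2.2 (Divisions [Fre87, AST90]).** Given a connected $K_h$-minor-free graph on $n$ vertices and an integer $r\ge2$, one can partition its edges in time $O(n^{3/2})$ into connected subgraphs, called *pieces*, with at most $r$ vertices each. A vertex is a *boundary vertex* if it lies in several pieces, and *internal* otherwise. Each piece has $O(\sqrt r)$ boundary vertices, and these numbers sum to $O(n/\sqrt r)$.

This is Frederickson's construction run with the separators of [AST90], after which pieces are split into their connected components.

**Fact 2.3 (Range Trees [Ben80]).** A set of $m$ points in a constant dimension, each with a value, can be preprocessed in time $\tilde O(m)$. Then, for any axis-parallel box, the sum or the minimum of the values in the box can be found in time $\tilde O(1)$. The points in the box can be listed in time $\tilde O(1)$ plus their number.

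**Voronoi Diagrams.** Let $P$ be a connected $K_h$-minor-free graph with numbered vertices. A *site* is a vertex $p$ with a real *offset* $a_p$. Site $p$ *beats* site $q$ at $x$ if
$$(a_p+d_P(p,x),\,p)<(a_q+d_P(q,x),\,q)$$
lexicographically. The triangle inequality gives the following property.

$(\ast)$ If $y$ lies on a shortest path from $p$ to $x$, and $q$ beats $p$ at $y$, then $q$ beats $p$ at $x$.

For a nonempty set $S$ of sites, the *owner* $\mathrm{own}_S(x)$ is the site that beats all others at $x$. The *cell* of $p$ is the set of vertices it owns. By $(\ast)$, a nonempty cell of $p$ is connected and contains $p$.

Call $S$ *reduced* if all its cells are nonempty, or equivalently if every site owns itself. Deleting the sites with empty cells changes no owner, and every nonempty subset of a reduced set is reduced.

Two sites are *neighbors* if an edge joins their cells. For reduced $S$, the neighbor relation is a minor of $P$. Hence, by Fact 2.1, at most $|S|/4$ sites have more than $K$ neighbors.

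For a set $N$ of sites and a site $p\notin N$, let
$$Z(p,N):=\{x\in V(P): p\text{ beats every site of }N\text{ at }x\}.$$

**Lemma 2.4.** Let $S$ be reduced with $|S|\ge2$, and let $N$ be the set of neighbors of $p\in S$. For every $x\in Z(p,N)$, we have $\mathrm{own}_S(x)=p$ and $\mathrm{own}_{S\setminus\{p\}}(x)\in N$. In particular, the best and the second-best site at any vertex are neighbors.

*Proof.* Suppose that $p$ does not own $x$. Let $y$ be the first vertex outside the cell of $p$ on a shortest path from $p$ to $x$. The owner of $y$ is in $N$ and beats $p$ at $y$, so by $(\ast)$ it beats $p$ at $x$. This contradicts $x\in Z(p,N)$.

Now let $q=\mathrm{own}_{S\setminus\{p\}}(x)$. A shortest path from $q$ to $x$ starts outside the cell of $p$ and ends inside it. Let $y$ be its last vertex outside this cell, and let $q'\in N$ be the owner of $y$. If $q'\ne q$, then $q'$ beats $q$ at $y$ and hence at $x$, contradicting the choice of $q$. Thus $q=q'\in N$. ∎

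## 3 Framework

In this section we fix a piece $P$ with at most $r$ vertices and boundary $B$, where $1\le|B|=O(\sqrt r)$. Sites are always taken from $B$, and their offsets are known only at query time. We also fix a set $W$ with $B\subseteq W\subseteq V(P)$, which is chosen in Section 4.1.

The weight of each vertex of $G$ is assigned to exactly one piece containing it. When working in $P$, the symbols $w$ and $X$ refer to the weights assigned to $P$.

We precompute all distances $d_P$. For each $p\in B$ we also fix a shortest-path tree rooted at $p$, and an order $\prec_p$ on $V(P)$ in which every vertex comes after its parent.

**Lemma 3.1 (Few Sites).** After $\tilde O(r^{K/2+2})$ preprocessing, the following operations are supported for all distinct $p,q\in B$, all $N\subseteq B\setminus\{p\}$ with $|N|\le K$, and all offsets.

(a) If $q\notin N$, find the $\prec_p$-first vertex of $Z(p,N)\cap Z(q,N)$, or report that there is none.

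(b) List $Z(p,N)\cap Y$, where $Y\in\{B,W\}$.

(c) Compute $\sum_{x\in Z(p,N)}w(x)\,d_P(p,x)^i$ for $0\le i\le z$. Given $\tau$, count the points $x\in X\cap Z(p,N)$ with $d_P(p,x)>\tau$.

Each operation takes time $\tilde O(1)$ plus the size of its output.

*Proof.* Site $p$ beats site $u$ at $x$ exactly when $d_P(u,x)-d_P(p,x)$ exceeds $a_p-a_u$, with equality allowed if $p<u$. Thus each of the above sets is a box in $O(K)$ coordinates that do not depend on the offsets. We build the range trees of Fact 2.3 for each of the $O(|B|^{K+2})=O(r^{K/2+1})$ choices of $(p,q,N)$, at cost $\tilde O(r)$ each. ∎

### 3.1 Iterative Site Reduction

**Definition 3.2 (Guards and Reductions).** A nonempty set $N\subseteq S\setminus\{p\}$ *guards* $p$ in $S$ if $\mathrm{own}_{S\setminus\{p\}}(x)\in N$ for every $x\in Z(p,N)$.

A *reduction* of a reduced set $S$ is a sequence $S=S_0\supset S_1\supset\dots\supset S_t$, with $|S_t|=1$ and $t=O(\log|S|)$, together with the following data. Every $p\in S_j\setminus S_{j+1}$ has a set $N_p\subseteq S_{j+1}$ of size at most $K$ that guards $p$ in $S_j$.

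If $N$ guards $p$ in $S$, then $Z(p,N)$ is exactly the cell of $p$. Indeed, on $Z(p,N)$ the site $p$ beats the best other site, and the reverse inclusion is immediate.

**Lemma 3.3 (Iterative Site Reduction).** Suppose that a reduction of $S$ is given.

1. Let $\psi(x,p)$ be any function with values in a real vector space, and put $\Psi(T):=\sum_{x\in V(P)}\psi(x,\mathrm{own}_T(x))$. Then
$$\Psi(S)=\Psi(S_t)+\sum_{p\in S\setminus S_t}\big(\Psi(N_p\cup\{p\})-\Psi(N_p)\big).\tag{1}$$
2. For $Y\in\{B,W\}$, the owners of all vertices of $Y$ can be computed in time $\tilde O(|S|+|Y|)$.

*Proof.* Fix a round $j$ and a vertex $x$, and consider a site $p\in S_j\setminus S_{j+1}$.

If $p\ne\mathrm{own}_{S_j}(x)$, then $x\notin Z(p,N_p)$. So $x$ has the same owner in $N_p\cup\{p\}$ as in $N_p$, and it contributes zero to the term of $p$.

If $p=\mathrm{own}_{S_j}(x)$, then the second-best site of $S_j$ at $x$ lies in $N_p\subseteq S_{j+1}$. This site is therefore the owner of $x$ both in $N_p$ and in $S_{j+1}$. So $x$ contributes $\psi(x,\mathrm{own}_{S_j}(x))-\psi(x,\mathrm{own}_{S_{j+1}}(x))$ to the term of $p$.

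If the owner of $x$ is not removed in round $j$, then the last difference is zero. Hence the terms of round $j$ sum to $\Psi(S_j)-\Psi(S_{j+1})$, and summing over $j$ proves (1).

For the second part, assign all of $Y$ to the site in $S_t$, and undo the rounds from last to first. To undo a round, reassign $Z(p,N_p)\cap Y$ to $p$ for each site $p$ removed in it, using Lemma 3.1(b). These sets are distinct cells of $S_j$, so they are disjoint. Each round therefore lists at most $|Y|$ vertices. ∎

### 3.2 Finding Guards

By Lemma 2.4, the neighbors of a site guard it. Algorithm 1 finds a guard from any superset of the neighbors. It always examines the $\prec_p$-first problematic vertex, which ensures that it picks only true neighbors.

**Algorithm 1.** $\mathrm{Guard}(p,Q)$, where $Q\subseteq S\setminus\{p\}$ contains all neighbors of $p$.

1. Let $N:=\emptyset$.
2. Using Lemma 3.1(a), find the $\prec_p$-first vertex $x$ of $\bigcup_{q\in Q\setminus N}\big(Z(p,N)\cap Z(q,N)\big)$. If there is none, return $N$.
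3. If $|N|=K$, report failure. Otherwise add $\mathrm{own}_Q(x)$ to $N$ and go to step 2.

**Lemma 3.4.** Let $S$ be reduced with $|S|\ge2$. Algorithm 1 runs in time $\tilde O(|Q|)$, and any set it returns guards $p$ in $S$. It does not fail if $p$ has at most $K$ neighbors.

*Proof.* Call a vertex $x$ *bad* if $x\in Z(p,N)$ and $\mathrm{own}_{S\setminus\{p\}}(x)\notin N$. If no vertex is bad, then $N$ is nonempty and guards $p$.

Otherwise, let $x$ be the $\prec_p$-first bad vertex, and let $q=\mathrm{own}_{S\setminus\{p\}}(x)$. We claim that $q$ is a neighbor of $p$.

- If $p$ owns $x$, this follows from Lemma 2.4.
- If not, then $x\neq p$, so $x$ has a parent $y$ in the tree of $p$. By $(\ast)$ we have $y\in Z(p,N)$. Since $y\prec_p x$, the vertex $y$ is not bad, so $p$ owns $y$. The owner of $x$ is $q$, and the edge $yx$ joins the two cells.

This proves the claim. It follows that $q\in Q\setminus N$, that $q=\mathrm{own}_Q(x)$, and that $x$ belongs to the union in step 2. Every vertex of that union is bad. So step 2 finds exactly $x$ when a bad vertex exists, and finds nothing otherwise.

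Each execution of step 3 that does not fail adds a new neighbor of $p$ to $N$, so failure requires more than $K$ neighbors. There are at most $K+1$ iterations, each taking time $\tilde O(|Q|)$. ∎

**Lemma 3.5 (One Round).** Let $S$ be reduced with $s=|S|\ge2$. Suppose we are given $S'\subseteq S$ with $|S'|\ge3s/4$, and for each $p\in S'$ a set $Q_p\subseteq S\setminus\{p\}$ containing all neighbors of $p$. Then one round of a reduction, removing $\Omega(s)$ sites, can be computed in time $\tilde O(s+\sum_{p\in S'}|Q_p|)$.

*Proof.* Run Algorithm 1 for each $p\in S'$. At most $s/4$ sites have more than $K$ neighbors, so it succeeds on a set $D$ of at least $s/2$ sites. Join each $p\in D$ to the sites of its guard that lie in $D$. The resulting graph has at most $K|D|$ edges, so at least half of its vertices have degree at most $4K$. Among these, greedily choose an independent set, which has size $\Omega(s)$, and remove it. By independence, no guard of a removed site contains a removed site. ∎

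**Corollary 3.6 (Evaluation in Groups).** Let $S\subseteq B$ be any set of $s\ge1$ sites, let $Y\in\{B,W\}$, and let $g\ge1$ be an integer. The owners of all vertices of $Y$ can be computed in time $\tilde O(sg+\lceil s/g\rceil\,|Y|)$.

*Proof.* Split $S$ into $\lceil s/g\rceil$ groups of size at most $g$. Consider a group of size $g'$. In time $O(g'^2)$, delete the sites that do not own themselves within the group. Then apply Lemma 3.5 repeatedly, taking all other remaining sites of the group as $Q_p$. This gives a reduction in time $\tilde O(g'^2)$, and Lemma 3.3 gives the owners of $Y$ within the group. Finally, for each vertex of $Y$, take the best of its owners over all groups. ∎

## 4 Cost Oracles

We now prove Theorem 1.2. Section 4.1 computes the cost of a piece from the distances to its boundary. Section 4.2 computes these distances, and Section 4.3 combines the two.

### 4.1 The Cost of a Piece

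Put $\lambda:=\lceil r^{1/5}\rceil\ge2$. Apply Fact 2.2 to $P$ with parameter $\lambda$, and let $W$ consist of $B$ and the boundary vertices of this finer division. Then
$$|W|\le|B|+O(|P|\,r^{-1/10}).$$
Each component $H$ of $P-W$ lies, together with its neighborhood $\partial H\subseteq W$, in a single piece of the finer division. Hence $|\partial H|\le\lambda$.

Let $\mathcal E$ be the family of all *distinct* sets that are either a neighborhood $\partial H$ or an edge of $P[W]$. Both $W$ and $\mathcal E$ are computed during preprocessing. The next bound is standard, and we include its proof.

**Lemma 4.1.** $\sum_{e\in\mathcal E}|e|=O(|W|)$.

*Proof.* Start with the graph $M=P[W]$, and go through the components $H$ of $P-W$. If two vertices of $\partial H$ are not yet adjacent in $M$, add one such edge and call $H$ *used*. The final $M$ is a minor of $P$, so at most $\kappa|W|$ components are used.

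The neighborhood of an unused component is a clique of $M$. Since $M$ is $2\kappa$-degenerate, it has at most $2^{2\kappa}|W|$ nonempty cliques. Hence there are $O(|W|)$ distinct neighborhoods.

Now contract one component for each distinct neighborhood to a single vertex, and delete the other components. This gives a minor with $O(|W|)$ vertices, and therefore with $O(|W|)$ edges. ∎

Let $S\subseteq B$ be a reduced set of $s$ sites. For $e\in\mathcal E$, define the *list* $L_e:=\{\mathrm{own}_S(x):x\in e\}$, which has size at most $\lambda$. Two distinct sites are *close* if some list contains both. The count in the next lemma uses the sampling argument of Clarkson and Shor [CS89].

**Lemma 4.2 (Close Pairs).** Neighbors are close, and there are at most $4\kappa\lambda s$ close pairs.

*Proof.* A cell is connected and contains its site, which lies in $W$. Therefore,
$$\text{a cell that meets }H\cup\partial H\text{ also meets }\partial H.\tag{2}$$
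An edge joining two cells either lies in $P[W]$, or has both ends in $H\cup\partial H$ for some component $H$. In both cases the two sites are close.

For the count, fix for each close pair a set $e\in\mathcal E$ whose list contains the pair. For each $e\in\mathcal E$ that is not an edge, fix a component $H_e$ with $\partial H_e=e$. Sample each site independently with probability $1/\lambda$. A close pair *survives* if its two sites are the only sampled sites of its list. This has probability at least
$$\lambda^{-2}(1-1/\lambda)^\lambda\ge\frac1{4\lambda^2}.$$

Consider a surviving pair $\{p,q\}$ with set $e$. If $e$ is an edge, it joins the cells of $p$ and $q$. Otherwise, some path joins these two cells and has all its inner vertices in $H_e$. Passing to a subpath, we may assume that the inner vertices avoid both cells. By (2), they also avoid the cell of every other sampled site.

Different surviving pairs have different sets $e$, so their paths are internally disjoint. Thus the surviving pairs are the edges of a minor of $P$ whose vertices are the sampled sites. By Fact 2.1, their expected number is at most $\kappa s/\lambda$. Comparing the two estimates proves the bound. ∎

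Enumerating all pairs in every list is too slow. Algorithm 2 instead covers the close pairs that we need by $s$ sets of size $O(\lambda)$. Put $\Lambda:=\lceil32\kappa\lambda\rceil$.

**Algorithm 2.** Candidate neighbors for a reduced set $S$.

1. Compute the owners of $W$ by Corollary 3.6 with $g=\lceil r^{9/20}\rceil$. Form the lists $L_e$, all initially unused.
2. For each $p\in S$ in turn, let $U_p:=\emptyset$. While $|U_p|\le\Lambda$ and some unused list contains $p$, add the elements of that list to $U_p$ and mark the list as used.
3. Return $S':=\{p:|U_p|\le\Lambda\}$, and for each $p\in S'$ the set $Q_p:=\bigcup\{U_q:p\in U_q\}\setminus\{p\}$.

**Lemma 4.3 (Cost of a Piece).** Given offsets for all sites in $B$, put $f(x):=\min_{p\in B}\{a_p+d_P(p,x)\}$. The following can be computed in time $\tilde O(|B|\,r^{9/20}+|P|\,r^{-1/20})$:

- the sum $\sum_{x}w(x)f(x)^z$;
- the total weight of each cell;
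- the maximum of $f$ over $X$, if $X\neq\emptyset$.

*Proof.* Compute the owners of $W\supseteq B$ as in step 1 of Algorithm 2, and delete the sites that do not own themselves. We build a reduction of the remaining sites, running Algorithm 2 and then Lemma 3.5 in each round.

*Correctness of a round.* If $p\notin S'$, then $p$ is close to at least $\Lambda$ sites. By Lemma 4.2, at most $8\kappa\lambda s/\Lambda\le s/4$ sites have this property.

If $p\in S'$, then its loop ended because all lists containing $p$ had been used. Each of these lists is contained in some $U_q$. So $Q_p$ contains every site close to $p$, and hence every neighbor of $p$. Thus Lemma 3.5 applies.

*Time of a round.* Since $\lceil s/g\rceil=O(r^{1/20})$, step 1 takes time $\tilde O(s\,r^{9/20}+r^{1/20}|W|)$. In step 2, each site scans pointers to the lists containing it, and each list is added to some $U_p$ at most once. By Lemma 4.1 this takes time $\tilde O(|W|)$.

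Every $U_q$ has size at most $\Lambda+\lambda$, so
$$\sum_p|Q_p|\le\sum_q|U_q|^2=O(s\lambda^2)=O(s\,r^{2/5}).$$
Up to logarithmic factors, this also bounds the time of step 3 and of Lemma 3.5. There are $O(\log r)$ rounds, so the reduction is built within the claimed time.

*Evaluating the cost.* Apply (1) with $\psi(x,p)=w(x)(a_p+d_P(p,x))^z$. Every set $T$ on the right-hand side has at most $K+1$ sites, and the cell of $p$ in $T$ is $Z(p,T\setminus\{p\})$. By the binomial theorem and Lemma 3.1(c), each $\Psi(T)$ takes time $\tilde O(1)$.

For the cell weights, let $\psi(x,p)$ be $w(x)$ times the $p$-th unit vector. Each $\Psi(T)$ then has $O(1)$ nonzero coordinates, and is computed in the same way.

For the maximum, let $\psi(x,p)$ indicate that $x\in X$ and $a_p+d_P(p,x)>\tau$. Then (1) counts the points of $X$ with $f(x)>\tau$ in time $\tilde O(|B|)$. The maximum is the smallest of the values $a_p+d_P(p,x)$ for which this count is zero. These values form $|B|$ lists, whose sorted order is known from preprocessing. Take the middle element of each remaining list, weighted by the length of that list, and test their weighted median. Each test discards a constant fraction of the remaining values, so $O(\log r)$ tests suffice. ∎

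### 4.2 Distances to the Boundary

We need the known bound on the VC-dimension of balls [CEV07, BT15, LW24], which also follows from Lemma 2.4.

**Lemma 4.4.** The balls of $P$ have $O(m^{h-1})$ distinct intersections with any set of $m\ge1$ vertices.

*Proof.* By the Sauer–Shelah lemma, it suffices to show that no $h$ vertices are shattered by balls. Suppose they are, and make them sites with offset zero. For each site, some ball contains no other site, so its cell is nonempty. For each pair of sites, some ball contains exactly that pair. These two are the best and second-best sites at the center of the ball, so they are neighbors by Lemma 2.4. Contracting the cells gives a $K_h$ minor, a contradiction. ∎

**Lemma 4.5 (Online Relaxation).** Let $b=|B|$. After $\tilde O(r^{K/2+2})$ preprocessing, the following process takes total time $\tilde O(b^{2-1/(2h)})$. The vertices of $B$ are *settled* one at a time in any order, and each receives an offset when it is settled. After each step we report the minimum of $a_p+d_P(p,y)$ over settled $p$ and unsettled $y\in B$, together with a minimizing pair.

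*Proof.* Put $m:=\lceil b^{1/h}\rceil$ and $g:=\lceil\sqrt m\rceil$.

*Nearest unsettled vertex.* In preprocessing, split $B$ into $O(b/m)$ blocks of size at most $m$. By Lemma 4.4, each block has $O(m^{h-1})$ *traces*, meaning intersections with balls. For each $p\in B$, each radius in $\{d_P(p,y):y\in B\}$ and each block, store a pointer to the trace of the corresponding ball. This takes time $\tilde O(b^3)$.

During the process, maintain the number of unsettled vertices in every trace. Initializing these counters takes time $O(b\,m^{h-2})$, and settling a vertex updates $O(m^{h-1})$ of them. In total this is $O(b^{2-1/h})$.

We can now test in time $O(b/m)$ whether a ball around $p$ contains an unsettled vertex. A binary search on the radius, followed by a scan of one block, finds the unsettled vertex nearest to $p$. This takes time $\tilde O(b/m+m)=\tilde O(b^{1-1/h})$.

*Buffering.* Newly settled sites enter a buffer. When it holds $g$ sites, we *flush* it. For every unsettled $y$, we keep in a heap the minimum of $a_p+d_P(p,y)$ over all flushed sites $p$. By Corollary 3.6 with $Y=B$, a flush updates all these values in time $\tilde O(g^2+b)$. There are at most $b/g$ flushes, so they take total time $\tilde O(bg+b^2/g)$.

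After each step, we find the nearest unsettled vertex for each of the at most $g$ buffered sites, and compare the results with the top of the heap. Over all steps this takes time $\tilde O(g\,b^{2-1/h})$. Since $g=\Theta(b^{1/(2h)})$, all these bounds are $\tilde O(b^{2-1/(2h)})$. ∎

### 4.3 Proof of Theorem 1.2

Put $r:=\lceil n^{\alpha/(K+4)}\rceil$. We may assume that $2\le r<n$, so that every piece has a boundary vertex.

**Preprocessing and Updates.** Compute a division by Fact 2.2, and preprocess each piece as in Sections 3, 4.1 and 4.2. One piece takes time $\tilde O(r^{K/2+2})=O(n^\alpha)$, and there are $O(n)$ pieces. The total time is $O(n^{3/2})$. An update affects only one piece and leaves the division unchanged, so we preprocess that piece again.

**Query, Step 1: Initial Labels.** Call a piece *special* if one of its internal vertices is a center. There are at most $k$ special pieces, and in each we run Dijkstra's algorithm from its centers. Label every boundary vertex with the smallest distance found for it, with $0$ if it is a center, and with $\infty$ if neither applies. This step takes time $\tilde O(kr+n/\sqrt r)$.

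**Query, Step 2: Boundary Distances.** Consider the graph on the boundary vertices that has an edge of length $d_P(p,y)$ for every piece $P$ and all boundary vertices $p,y$ of $P$. A path in $G$ splits at boundary vertices into subpaths that each lie in one piece. Hence Dijkstra's algorithm on this graph, started from the initial labels, computes $d(C,p)$ for every boundary vertex $p$.

To run it, keep a global heap that contains the initial labels of the unsettled vertices and the current report of Lemma 4.5 from each piece. The minimum of this heap is the next vertex to be settled. We settle it, with its distance as offset, in every piece that contains it. Writing $B_P$ for the boundary of $P$, the total time is
$$\sum_P\tilde O\big(|B_P|^{2-1/(2h)}\big)\le\tilde O\big(r^{1/2-1/(4h)}\big)\sum_P|B_P|=\tilde O\big(n\,r^{-1/(4h)}\big).$$

**Query, Step 3: Costs.** In a special piece, compute all distances $d(C,x)$ explicitly, by running Dijkstra's algorithm from its centers and from its boundary vertices with their known distances.

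In any other piece $P$, a shortest path from $C$ to a vertex $x\in P$ stays in $P$ after its last boundary vertex. Therefore
$$d(C,x)=\min_{p\in B_P}\{d(C,p)+d_P(p,x)\},\tag{3}$$
and we apply Lemma 4.3 with offsets $a_p=d(C,p)$. Since $\sum_P|B_P|=O(n/\sqrt r)$ and $\sum_P|P|=O(n)$, this step takes time $\tilde O(kr+n\,r^{-1/20})$. Adding the costs of the pieces, and taking the largest of their maxima, answers the query.

As $h\ge5$, the whole query takes time $\tilde O(kr+n\,r^{-1/(4h)})$. This is $O(kn^\alpha+n^{1-c})$ for $c:=\alpha/(5h(K+4))$. Afterwards, any single distance $d(C,x)$ is either already known or given by (3) in time $O(\sqrt r)$. ∎

**Remark 4.6 (Directed Lengths).** All paths above run from a site or a center to a vertex, and all minors are taken in the underlying undirected graph. Symmetry of lengths is used only in Lemma 4.4. When the two directions of an edge have different lengths, we apply Lemma 2.4 there to the reversed graph, and the rest of the proof is unchanged.

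## 5 Applications

### 5.1 Exact Medians

**Corollary 5.1.** For every fixed $h\ge5$ and integer $z\ge1$ there is $c'=\Omega(1/(h\sqrt{\log h}))$ with the following property. In a $K_h$-minor-free graph with nonnegative real edge lengths, the values $\mathrm{cost}_z(X,\{v\})$ and $\max_{x\in X}d(v,x)$ for all $v\in V$ can be computed deterministically in total time $O(n^{2-c'})$. In particular, this bound holds for the exact median, the sum of all distances, the radius and the diameter.

*Proof.* Build the structure of Section 4.3 with $\alpha=1/2$. Run Dijkstra's algorithm on $G$ from every boundary vertex, in total time $\tilde O(n^2/\sqrt r)$. This replaces Steps 1 and 2 of all queries. Running Step 3 for every $v$ takes total time $\tilde O(nr+n^2r^{-1/20})$. So we may take $c'=1/(41(K+4))$. ∎

### 5.2 Dynamic Distances

**Corollary 5.2.** For every fixed $h\ge5$ and $\alpha\in(0,1/2]$, $K_h$-minor-free graphs admit a deterministic exact distance oracle that supports edge-length changes in time $O(n^\alpha)$ and distance queries in time $O(n^{1-c})$, with $c$ as in Theorem 1.2.

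*Proof.* To compute $d(u,v)$, query the structure of Theorem 1.2 with $C=\{u\}$, and then ask for the distance to $v$. ∎

### 5.3 Coresets in a Changing Metric

**Corollary 5.3.** Given $k\ge1$ and $\epsilon\in(0,1/2)$, the structure of Theorem 1.2 with $z=1$ can at any time produce a weighted subset of $X$ of size $\epsilon^{-4}k^2\,\mathrm{polylog}(k/\epsilon)$. With constant probability, this subset is an $\epsilon$-coreset for $k$-Median in the current metric. The running time is $\mathrm{poly}(k/\epsilon)\cdot\tilde O(n^{1-c})$.

*Proof.* We use three known results, each of which holds with probability close to $1$.

(i) Choose $O(k)$ centers $A$ one at a time, the first with probability proportional to $w(x)$, and each later one with probability proportional to $w(x)\,d(A,x)$. Then the cost of $A$ is within a constant factor of the $k$-Median optimum [Wei16].

(ii) Given such a set $A$, assign each point to a nearest center, and let $A(x)$ be the cluster of $x$. Draw $\mathrm{poly}(k/\epsilon)\cdot\tilde O(1)$ independent samples with probabilities proportional to
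$$w(x)\left(\frac{d(A,x)}{\mathrm{cost}_1(X,A)}+\frac1{w(A(x))}\right).$$
After reweighting, they form an $(\epsilon/3)$-coreset [BJKW21, Lemmas 3.6 and 4.1].

(iii) Any weighted set of $m$ points in $G$ can be reduced to an $(\epsilon/3)$-coreset of size $\epsilon^{-4}k^2\,\mathrm{polylog}(k/\epsilon)$. This takes time $\mathrm{poly}(m,k,1/\epsilon)$, given the distances between the $m$ points [BJKW21, Theorem 3.1 and Lemmas 3.6, 3.7 and 4.1].

It remains to implement the sampling. We store the total weight of each piece, which suffices for the first center. A query with center set $A$ gives the cost of each piece. Dijkstra's algorithm also records a nearest center for every boundary vertex, and we assign each point of a non-special piece to the center of its owner. The cell weights from Lemma 4.3 then give the weight of each cluster within each such piece. Special pieces are handled explicitly.

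Thus we know the probability mass of every piece under each of the above distributions. To draw a sample, we pick a piece according to its mass, and compute the owners and distances of its vertices explicitly in time $O(r^{3/2})$. If $\mathrm{cost}_1(X,A)$ ever equals zero, we instead return $A$ weighted by its clusters, which is an exact coreset. The distances needed in (iii) take one query per sampled point, followed by single-distance lookups. ∎

## References

- [AST90] N. Alon, P. Seymour, R. Thomas. A separator theorem for graphs with an excluded minor and its applications. STOC 1990.
- [Ben80] J. L. Bentley. Multidimensional divide-and-conquer. Commun. ACM, 1980.
- [BJKW21] V. Braverman, S. H.-C. Jiang, R. Krauthgamer, X. Wu. Coresets for clustering in excluded-minor graphs and beyond. SODA 2021. arXiv:2004.07718.
- [BT15] N. Bousquet, S. Thomassé. VC-dimension and Erdős–Pósa property. Discrete Math., 2015.
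- [Cab19] S. Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. ACM Trans. Algorithms, 2019.
- [CDRSS25] V. Cohen-Addad, A. Draganov, M. Russo, D. Saulpic, C. Schwiegelshohn. A tight VC-dimension analysis of clustering coresets with applications. SODA 2025. arXiv:2501.06588.
- [CEV07] V. Chepoi, B. Estellon, Y. Vaxès. Covering planar graphs with a fixed number of balls. Discrete Comput. Geom., 2007.
- [CK09] S. Cabello, C. Knauer. Algorithms for graphs of bounded treewidth via orthogonal range searching. Comput. Geom., 2009.
- [CK22] P. Charalampopoulos, A. Karczmarz. Single-source shortest paths and strong connectivity in dynamic planar graphs. J. Comput. Syst. Sci., 2022.
- [CKM19] V. Cohen-Addad, P. N. Klein, C. Mathieu. Local search yields approximation schemes for $k$-means and $k$-median in Euclidean and minor-free metrics. SIAM J. Comput., 2019.
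- [CPP19] V. Cohen-Addad, M. Pilipczuk, M. Pilipczuk. Efficient approximation schemes for uniform-cost clustering problems in planar graphs. ESA 2019. arXiv:1905.00656.
- [CS89] K. L. Clarkson, P. W. Shor. Applications of random sampling in computational geometry, II. Discrete Comput. Geom., 1989.
- [CZ00] S. Chaudhuri, C. D. Zaroliagis. Shortest paths in digraphs of small treewidth. Part I: Sequential algorithms. Algorithmica, 2000.
- [DHV20] G. Ducoffe, M. Habib, L. Viennot. Diameter computation on $H$-minor free graphs and graphs of bounded (distance) VC-dimension. SODA 2020.
- [FR06] J. Fakcharoenphol, S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. J. Comput. Syst. Sci., 2006.
- [Fre87] G. N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. SIAM J. Comput., 1987.
- [GKMSW21] P. Gawrychowski, H. Kaplan, S. Mozes, M. Sharir, O. Weimann. Voronoi diagrams on planar graphs, and computing the diameter in deterministic $\tilde O(n^{5/3})$ time. SIAM J. Comput., 2021.
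- [Kir83] D. Kirkpatrick. Optimal search in planar subdivisions. SIAM J. Comput., 1983.
- [Kle05] P. N. Klein. Multiple-source shortest paths in planar graphs. SODA 2005.
- [Kos84] A. V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. Combinatorica, 1984.
- [KPPS25] K. Kluk, M. Pilipczuk, M. Pilipczuk, G. Stamoulis. Faster diameter computation in graphs of bounded Euler genus. ICALP 2025.
- [KZ25] A. Karczmarz, D. W. Zheng. Subquadratic algorithms in minor-free digraphs: (weighted) distance oracles, decremental reachability, and more. SODA 2025.
- [LW24] H. Le, C. Wulff-Nilsen. VC set systems in minor-free (di)graphs and applications. SODA 2024.
- [RV13] L. Roditty, V. Vassilevska Williams. Fast approximation algorithms for the diameter and radius of sparse graphs. STOC 2013.
- [Tho84] A. Thomason. An extremal function for contractions of graphs. Math. Proc. Cambridge Philos. Soc., 1984.
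- [Wei16] D. Wei. A constant-factor bi-criteria approximation guarantee for $k$-means++. NeurIPS 2016.
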